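\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Distributed Maximal Fractional Matching:\\ Optimal Time and Optimal Denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dahal and Suomela showed that a distributed algorithm for \emph{maximal fractional matching} needs denominators as large as $2^{\lfloor\Delta/2\rfloor}$ if its running time depends only on the maximum degree $\Delta$. They attained this bound in $O(\Delta^3)$ rounds and asked whether $O(\Delta)$ rounds suffice. We show that they do, so one algorithm is optimal in both time and denominators.
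We then show that both costs drop exponentially if an additive $O(\log^* n)$ is allowed: there is a deterministic $O(\log\Delta+\log^* n)$-round algorithm with denominators polynomial in $\Delta$.
Finally, we prove that the faster of our two algorithms is optimal. For all $\Delta\le 2^{\sqrt{\log n}}$, the round complexity of maximal fractional matching is $\Theta(\min\{\Delta,\ \log\Delta+\log^* n\})$, with or without randomness.
\end{abstract}

\section{Introduction}

Two bounds are known for distributed algorithms that find a maximal fractional matching in time independent of the number of nodes $n$. Such an algorithm needs $\Omega(\Delta)$ rounds \cite{GHS}, and it needs denominators divisible by $2^{\lfloor\Delta/2\rfloor}$ \cite{DS}. Each bound is tight on its own. In this work we meet both with one algorithm. We also determine what happens when the running time may depend on $n$.

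\subsection{Fractional matching in time independent of $n$ is costly}

Let $G=(V,E)$ be a graph. For a function $x$ on $E$, the \emph{load} $x[v]$ of a node $v$ is the sum of $x(e)$ over the edges at $v$. A \emph{fractional matching} is a nonnegative $x$ with all loads at most $1$. A node of load $1$ is \emph{saturated}, and $x$ is \emph{maximal} if every edge has a saturated endpoint. We call $x$ \emph{$1/q$-integral} if all its values are multiples of $1/q$.

{\AA}strand et al.\ \cite{AFP} find a maximal fractional matching in $O(\Delta^2)$ rounds with denominator $2^{\Delta-1}$. {\AA}strand and Suomela \cite{AS} need only $O(\Delta)$ rounds, at the price of larger denominators. G\"o\"os, Hirvonen, and Suomela \cite{GHS} proved that this running time is optimal among those independent of $n$. Dahal and Suomela \cite{DS} identified $2^{\lfloor\Delta/2\rfloor}$ as the best possible denominator. Their algorithm takes $O(\Delta^3)$ rounds, and their main open question is whether this can be reduced to $O(\Delta)$.

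\subsection{What if we allow $O(\log^* n)$ more rounds?}

In $O(\Delta+\log^* n)$ rounds one can find an integral solution \cite{PR}, and for integral solutions $o(\Delta)+O(\log^* n)$ rounds are not enough \cite{BBH}. For fractional solutions there has been an exponential gap. To our knowledge, no $o(\Delta)+O(\log^* n)$-round algorithm was known, while the lower bound of \cite{GHS} does not cover such running times.

The best lower bound that does cover them, for unrestricted values, is
\[
\Omega\bigl(\min\{\log\Delta/\log\log\Delta,\ \sqrt{\log n/\log\log n}\}\bigr),
\]
due to Kuhn, Moscibroda, and Wattenhofer \cite{KMW}. The $\log\log$ factors were recently removed for integral matchings by Khoury and Schild \cite{KS}, and for $1/k$-integral matchings by Balliu, d'Amore, and Olivetti \cite{BDO}. On the algorithmic side, Ben-Basat et al.\ \cite{BEKS} quickly find fractional matchings in which every edge has an \emph{almost} saturated endpoint.

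\subsection{Contributions}

Our first result answers the question of Dahal and Suomela.

\begin{theorem}[Upper bound, independent of $n$]\label{thm:linear}
There is a deterministic $O(\Delta)$-round algorithm in the port-numbering model that finds a maximal fractional matching whose values are multiples of $2^{-\lfloor\Delta/2\rfloor}$.
\end{theorem}

The second shows that, unlike for integral matchings, the linear dependence on $\Delta$ can be avoided.

\begin{theorem}[Upper bound, logarithmic in $\Delta$]\label{thm:log}
There is a constant $c$ such that, for all integers $\Delta\ge2$ and $q\ge\Delta^c$, a $1/q$-integral maximal fractional matching can be found deterministically in $O(\log\Delta+\log^* n)$ rounds in the LOCAL model.
\end{theorem}

The third shows that there is no further way to save time.

\begin{theorem}[Lower bound]\label{thm:lower}
Every randomized LOCAL algorithm that finds a maximal fractional matching, with arbitrary real values, in $n$-node trees of maximum degree at most $\Delta$ needs
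\[
\Omega\bigl(\min\{\Delta,\ \log\Delta+\log^* n,\ \sqrt{\log n}\}\bigr)
\]
rounds.
\end{theorem}

All hidden constants are absolute, and lower bounds are meant up to an additive constant. Table~\ref{tab} compares the algorithms. Together, the theorems give the following characterization.

\begin{corollary}\label{cor:main}
Let $2\le\Delta\le2^{\sqrt{\log n}}$. The deterministic and the randomized complexity of maximal fractional matching are both $\Theta(\min\{\Delta,\ \log\Delta+\log^* n\})$.
\end{corollary}

\begin{corollary}\label{cor:q}
Let $2\le\Delta\le2^{\sqrt{\log n}}$, and let $q\ge\Delta^c$ satisfy $\log^* q=O(\log\Delta)$. The complexity of $1/q$-integral maximal fractional matching is $\Theta(\min\{\Delta,\ \log\Delta+\log^* n\})$ if $2^{\lfloor\Delta/2\rfloor}$ divides $q$, and $\Theta(\log\Delta+\log^* n)$ otherwise.
\end{corollary}

\begin{table}[t]
\centering
\begin{tabular}{lll}
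\toprule
Denominator & Rounds & Reference\\
\midrule
$2^{\Delta-1}$ & $O(\Delta^2)$ & \cite{AFP}\\
larger than $2^{\Delta}$ & $O(\Delta)$ & \cite{AS}\\
$2^{\lfloor\Delta/2\rfloor}$ & $O(\Delta^3)$ & \cite{DS}\\
$2^{\lfloor\Delta/2\rfloor}$ & $O(\Delta)$ & Theorem~\ref{thm:linear}\\
\midrule
$1$ & $O(\Delta+\log^* n)$ & \cite{PR}\\
any $q\ge\Delta^c$ & $O(\log\Delta+\log^* n)$ & Theorem~\ref{thm:log}\\
\bottomrule
\end{tabular}
\caption{Deterministic algorithms for maximal fractional matching.}\label{tab}
\end{table}

Theorem~\ref{thm:log} does need $q$ to be polynomially large. The support of a $1/q$-integral solution is a $0$-maximal $q$-matching in the sense of Brandt and Olivetti \cite{BO}. For fixed $\gamma>0$, $q\le\Delta^{1-\gamma}$, and large $\Delta$ and $n$, they show that finding one deterministically takes $\Omega(\min\{\Delta/q,\log n/\log\log n\})$ rounds.

The saturated nodes of a maximal fractional matching form a $2$-approximate minimum vertex cover. Hence Theorem~\ref{thm:log} also finds such a cover in $O(\log\Delta+\log^* n)$ rounds.

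\subsection{Key new ideas}

\begin{itemize}
\item Theorem~\ref{thm:linear} uses the two-phase plan of \cite{AS}: first each edge gets a saturated endpoint or two distinguishable endpoints, and then the method of \cite{PR} finishes. The new part is the first phase. If a node looks exactly like its neighbors, its port connections form an involution, and one orbit of the involution suffices to saturate it. For odd degrees there is an orbit of size one, so no precision is lost. This refines the parity argument of \cite{DS}.

\item For Theorem~\ref{thm:log} we first find an almost maximal solution in which \emph{every} edge has value at least $1/(2\Delta)$. Small errors can then be moved along arbitrary paths and collected in a ruling set. With the usual ruling sets \cite{AGLP}, the errors could grow by a factor of $\Delta^{\Theta(\log\Delta)}$ on the way. We use an error-correcting code to build a ruling set for which the growth is polynomial.

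\item For Theorem~\ref{thm:lower} we make the unfold-and-mix argument of \cite{HS,GHS} tolerate errors. That argument follows a disagreement on one loop. We follow a signed sum over many loops, and by unfolding half of them at once we lose only a constant factor per step. The error tolerance lets us remove the identifiers by averaging or by round elimination, even though the outputs are real numbers.
\end{itemize}

\section{Preliminaries}

\subsection{Model of computing}

The input graph is simple, and all nodes know an upper bound $\Delta$ on its degrees. In each synchronous round, every node exchanges messages of any size with its neighbors. At the end, every node announces the values of its edges.

\paragraph{PN model.} Nodes are anonymous and deterministic. A node of degree $j$ refers to its edges by \emph{ports} $1,\dots,j$, chosen by an adversary.

\paragraph{LOCAL model.} In addition, nodes know $n$ and have distinct identifiers from a polynomial range that contains $\{1,\dots,n\}$. A randomized algorithm also has private random bits. It must always stop within its time bound, and it may fail with probability at most $1/n$.

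\subsection{PO rules and loopy graphs}

The lower bound passes through a form of the PO model (port numbering and orientation), as in \cite{GHS,DS}. Fix a number $k$ of colors. A \emph{colored digraph} is a directed multigraph with arc colors from $\{1,\dots,k\}$ in which every node has at most one outgoing and at most one incoming arc of each color. A loop is both outgoing and incoming. A \emph{direction} is a color together with the word ``out'' or ``in''. The \emph{radius-$r$ view} of $v$ is the set of direction sequences of the walks of length at most $r$ from $v$, where arcs may be traversed either way. There are at most $2^{(2k)^{r+1}}$ such views.

A \emph{PO tree} is a colored digraph that is an infinite tree with all degrees between $2$ and $\Delta$. A \emph{PO rule of radius $R$} assigns a real value to every arc of every PO tree. The value of an arc at $v$ must be determined by its direction at $v$ and the radius-$R$ view of $v$.

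A \emph{loopy graph} is a finite colored digraph with a loop at every node. When we discuss loopy graphs we assume $2k\le\Delta$, so that their universal covers are PO trees. Every copy of a node in the cover has the same views as the node itself. Hence a PO rule $z$ gives all copies of an arc of a loopy graph $G$ the same value, and we regard this as the value of the arc. Let $z_G(v,a)$ be the total value of the arcs of color $a$ at $v$, with a loop counted twice, and let $z_G[v]=\sum_a z_G(v,a)$.

\begin{definition}
A PO rule $z$ is \emph{$(m,\eps)$-saturating} if $|z_G[v]-1|\le\eps$ whenever $v$ has at least $m$ loops in a loopy graph $G$.
\end{definition}

\section{Lower bound result}

Throughout this section, $\A$ is a randomized $T$-round algorithm for maximal fractional matching in $n$-node trees of maximum degree at most $\Delta$. We put $N=(2k)^{T+4}$, which bounds the size of a ball of radius $T+3$ in a PO tree.

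\subsection{High-level plan}

The first lemma says that PO rules cannot even approximately saturate loopy graphs.

\begin{lemma}\label{lem:mix}
Let $R,m\ge1$. No PO rule of radius $R$ is $(m,\eps)$-saturating in either of these cases:
\begin{enumerate}[label=(\alph*),noitemsep]
\item $k=2^{R+1}m$ and $\eps=16^{-R}/4$;
\item $m=1$, $k=2R+2$, and $\eps=(8k)^{-R}/4$.
\end{enumerate}
\end{lemma}

The next two lemmas turn $\A$ into a PO rule, using random and adversarial identifiers, respectively.

\begin{lemma}\label{lem:random}
Let $2k\le\Delta$, $n>N^2$, and $\eta=(N^2+1)/n$. There is a PO rule of radius $T+2$ that is $(m,\ 2/\sqrt m+2k\sqrt\eta)$-saturating for every $m\ge1$.
\end{lemma}

\begin{lemma}\label{lem:adv}
There is a constant $C$ such that the following holds for all integers $k,q\ge1$ with $\log^* n\ge C(T+\log^*(2kq))$. Some PO rule of radius $2T+1$ gives, in every PO tree, a $1/q$-integral fractional matching in which each arc has an endpoint of load at least $1-2k/q$. If $\A$ outputs only multiples of $1/q$, this fractional matching is maximal.
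\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
First take $R=T+2$, $\eps=16^{-R}/4$, $m=(4/\eps)^2$, and $k=2^{R+1}m=2^{9R+9}$. If $\Delta\ge2k$ and $n\ge(N^2+1)(4k/\eps)^2$, then Lemma~\ref{lem:random} contradicts Lemma~\ref{lem:mix}(a). The threshold for $n$ is $2^{O(R^2)}$, so
\begin{equation}\label{eq:first}
T=\Omega\bigl(\min\{\log\Delta,\sqrt{\log n}\}\bigr).
\end{equation}

Next take $R=2T+1$, $k=2R+2$, and $q=(8k)^{R+1}$. Suppose that $\Delta\ge2k$ and that $\log^* n$ exceeds a large constant times $T+1$. Then Lemma~\ref{lem:adv} applies. The two ends of a copy of a loop have the same views, and therefore the same load. So the resulting rule is $(1,2k/q)$-saturating. As $2k/q=(8k)^{-R}/4$, this contradicts Lemma~\ref{lem:mix}(b). Hence
\begin{equation}\label{eq:second}
T=\Omega\bigl(\min\{\Delta,\log^* n\}\bigr).
\end{equation}
The theorem follows from \eqref{eq:first} if $\log\Delta\ge\log^* n$, and from \eqref{eq:second} otherwise.
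\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:main} and~\ref{cor:q}]
Everything follows from the three theorems, except the lower bound when $2^d$ does not divide $q$, where $d=\lfloor\Delta/2\rfloor$. For this we use \cite[Lemma~3.2]{DS}. It states that no constant-time algorithm with port numbers and an orientation finds a maximal fractional matching in the unfoldings of all loopy graphs of maximum degree $2d$ using only rationals whose reduced denominators are not divisible by $2^d$.

Color each arc of such an unfolding by its pair of port numbers. This gives a PO tree with $k=\Delta^2$ colors. So the conclusion of Lemma~\ref{lem:adv} fails, and $T>(\log^* n)/C-\log^*(2\Delta^2q)$. The last term is $O(\log\Delta)$. Together with \eqref{eq:first}, this gives $T=\Omega(\log\Delta+\log^* n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mix}}

\paragraph{Assumptions.}
Suppose that $z$ is such a rule. In case (a), let $b=2$ and $\lambda_i=2^{R-i}m$. In case (b), let $b=k$ and $\lambda_i=R-i+1$. In both cases $k=2\lambda_0$, $\lambda_R=m$, and $\eps=(8b)^{-R}/4$. Put $\delta_i=(4b)^{-i}/4$.

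\paragraph{Properties.}
We construct loopy graphs $G_i$ and $H_i$ for $i=0,\dots,R$. Some nodes are \emph{shared}, meaning that they belong to both graphs. Every node $v$ has a sign $\sigma(v)\in\{-1,1\}$. We also keep a set $\Lambda_i$ of pairs $(v,a)$ such that $v$ is shared and has a loop of color $a$ in both graphs. For a graph $F$ and a set $S$ of pairs, write
\[
Z_F(S)=\sum_{(v,a)\in S}\sigma(v)\,z_F(v,a).
\]
The construction satisfies:
\begin{enumerate}[label={\bfseries P\arabic*},noitemsep]
\item Both graphs have $2^i$ nodes, and every node has at least $\lambda_i$ loops.
\item The ends of every non-loop arc have opposite signs.
\item Every shared node has the same radius-$i$ view in both graphs.
\item $|Z_{G_i}(\Lambda_i)-Z_{H_i}(\Lambda_i)|\ge\delta_i$.
\end{enumerate}

\paragraph{Base case.}
Let $G_0$ be one node of sign $1$ with $k$ loops. Let $\Lambda_0$ be the $k/2$ loops of smallest value, so that $Z_{G_0}(\Lambda_0)\le(1+\eps)/2$. Let $H_0$ be the same node with only these loops. Then $Z_{H_0}(\Lambda_0)\ge1-\eps$, and the difference is at least $1/4$. Radius-$0$ views are trivial, so all four properties hold.

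\paragraph{Inductive step.}
Let $i<R$, and write $G=G_i$ and $H=H_i$.
\begin{enumerate}[label={\bfseries S\arabic*}]
\item Split $\Lambda_i$ into $b$ classes, dividing the pairs of each node as evenly as possible. By \textbf{P4}, some class $S$ has $|Z_G(S)-Z_H(S)|\ge\delta_i/b$.
\item For $F,F'\in\{G,H\}$, build $FF'$ from disjoint copies of $F$ and $F'$. For every $(v,a)\in S$, replace the loops of color $a$ at the two copies of $v$ by two opposite arcs of color $a$ between these copies. The first copy keeps its node names and signs. In the second copy all signs are reversed.
\item We have $Z_{GH}(S)=Z_{HG}(S)$, since both are read from the same new arcs. This number differs by at least $\delta_i/(2b)$ from $Z_G(S)$ or from $Z_H(S)$. After exchanging the names of $G$ and $H$ if necessary, it differs this much from $Z_G(S)$.
\item Put $G_{i+1}=GG$ and $H_{i+1}=GH$. The shared nodes are those of the first copy of $G$, and $\Lambda_{i+1}$ consists of all loops of $G$ outside $S$.
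\end{enumerate}

A node with $\lambda\le k$ loops loses at most $\lceil\lambda/b\rceil$ of them, which gives \textbf{P1}. The reversal of signs gives \textbf{P2}.

For \textbf{P3}, note that the radius-$j$ view of a node is determined by its directions and the radius-$(j-1)$ views of the neighbors in these directions. Step \textbf{S2} only replaces a neighbor by its other copy. In $GG$ this changes no view, and so $Z_{GG}(S)=Z_G(S)$. In $GH$, the two copies had equal views up to radius $i$. By induction on $j$, every node of $GH$ therefore keeps its radius-$j$ view for all $j\le i+1$.

For \textbf{P4}, let $F$ be $GG$ or $GH$, and add up the signed loads in the first copy of $G$. The non-loop arcs of $G$ cancel by \textbf{P2}, so
\[
\sum_{v\in V(G)}\sigma(v)\,z_F[v]=Z_F(S)+Z_F(\Lambda_{i+1}).
\]
Every node still has at least $m$ loops. Hence the left-hand sides for the two choices of $F$ differ by at most $2^{i+1}\eps$, which is at most $\delta_{i+1}$. It follows that
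\[
|Z_{GG}(\Lambda_{i+1})-Z_{GH}(\Lambda_{i+1})|\ge\frac{\delta_i}{2b}-\delta_{i+1}=\delta_{i+1}.
\]

\paragraph{Conclusion.}
The rule has radius $R$, so \textbf{P3} gives $Z_{G_R}(\Lambda_R)=Z_{H_R}(\Lambda_R)$. This contradicts \textbf{P4}. \qed

\subsection{Proof of Lemma~\ref{lem:random}}

To run $\A$ in a PO tree, number the ports of each node according to a fixed order of the directions. The output of a node is then determined by its radius-$(T+1)$ view and by the identifiers and random bits within distance $T$.

\begin{observation}\label{obs:embed}
Let $n\ge N$, and suppose that the nodes within distance $T+3$ of $v$ have distinct identifiers from $\{1,\dots,n\}$. With probability at least $1-1/n$, the output of $\A$ is \emph{correct around $v$}: the edges at $v$ and at its neighbors get consistent values in $[0,1]$, these nodes have load at most $1$, and every edge at $v$ has a saturated endpoint.
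\end{observation}

\begin{proof}
Take the ball of radius $T+3$ around $v$. Attach a path to one of its leaves to get an $n$-node tree, and hand out the unused identifiers. This is a legal input, and the nodes within distance $2$ of $v$ cannot tell it from the PO tree.
\end{proof}

Give each node an independent \emph{seed}, consisting of a uniform identifier from $\{1,\dots,n\}$ and random bits. Let $X(e)$ be the value that the tail of $e$ announces for $e$. If the tail sees a repeated identifier, or does not announce a number in $[0,1]$, put $X(e)=0$. Then $z(e)=\mathbb{E}X(e)$ is a PO rule of radius $R=T+2$. By Observation~\ref{obs:embed}, $X$ is correct around any given node with probability at least $1-\eta$.

Consider a node with at least $m$ loops in a loopy graph, and a copy $v$ of it in the universal cover. Let $p=\Pr[X[v]\ne1]$. Then
\[
1-p\le z[v]\le1+2k\eta,
\]
so it suffices to show that $p\le2/\sqrt m+\sqrt\eta$. We use a correlation bound of a known type (cf.\ \cite{BSV}), and include a proof.

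Fix $m$ of the loops. Their copies span a $2m$-regular tree $\Gamma$ through $v$. For $w\in\Gamma$, let $f_w$ be the indicator of $X[w]\ne1$ minus $p$, and write $f=f_v$. For each of the $m$ loops, an automorphism of the cover takes $v$ to its out-neighbor along that loop. Permuting the seeds by this automorphism is a unitary operator on square-integrable functions of the seeds. Let $P$ be the average of these $m$ operators and their inverses. Then $P$ is self-adjoint, and $P^{2j}f$ is the average of $f_w$ over the endpoint $w$ of a $2j$-step simple random walk in $\Gamma$ from $v$.

If $w$ is at distance more than $2R$ from $v$, then $f_w$ and $f$ are independent. For $j>R$, a walk that ends within distance $2R$ takes at least $j-R$ steps towards $v$. Each step does so with conditional probability at most $1/m$. Thus
\[
\langle P^{2j}f,f\rangle\le4^j m^{R-j}\|f\|^2 .
\]
The spectral theorem and Jensen's inequality give $|\langle Pf,f\rangle|^{2j}\le\|f\|^{4j-2}\langle P^{2j}f,f\rangle$. Letting $j\to\infty$, we get
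\[
|\langle Pf,f\rangle|\le\frac{2}{\sqrt m}\|f\|^2\le\frac{2p}{\sqrt m}.
\]
Two adjacent nodes both have load different from $1$ with probability at most $\eta$, so $\langle Pf,f\rangle\le\eta-p^2$. Therefore $p^2\le2p/\sqrt m+\eta$, which implies the required bound. \qed

\subsection{Proof of Lemma~\ref{lem:adv}}

We use round elimination \cite{Linial,Brandt} to reach zero rounds, remove the identifiers there, and then go back. This follows the plan of Grunau, Rozho\v{n}, and Brandt \cite{GRB}. To keep identifiers distinct we use an \emph{ID graph} \cite{BCG,BGR}. We give the details because we need bounds that are uniform in $k$ and $q$.

\begin{lemma}\label{lem:id}
For all $k\ge1$ and $M,g\ge2$, there is a directed multigraph $I$ with $(kM)^{O(g)}$ nodes and arc colors from $\{1,\dots,k\}$ such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $I$ has no cycle of length at most $g$, even if directions are ignored;
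\item every node has an incoming and an outgoing arc of every color;
\item in every partition of the nodes into $M$ classes, some class spans arcs of all colors.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=16kM$, $r=3h^2$, $\nu=16(2kr)^g$, and $s=\nu/h$. Take $\nu$ nodes. For each color and each ordered pair of distinct nodes, add an arc independently with probability $r/\nu$. With probability at least $1-k4^\nu e^{-3\nu}>3/4$, there is an arc of every color from every $s$-set to every $s$-set disjoint from it. The expected number of cycles of length at most $g$ is at most $2(2kr)^g=\nu/8$. So some outcome has the first property and at most $\nu/4$ short cycles.

Delete a node from each short cycle. Then repeatedly delete nodes that violate (ii). Fewer than $2s$ nodes are deleted for lacking an outgoing arc of a given color, since there would be such an arc from the first $s$ of them to the next $s$. The same bound holds for incoming arcs. So this stage deletes at most $4ks\le\nu/4$ nodes, and at least $\nu/2$ nodes remain. In any partition, some class has at least $\nu/(2M)\ge2s$ nodes, which gives (iii).
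\end{proof}

\paragraph{Parameters.}
Let $M_T=(q+2)^{2k}$ and $M_{t-1}=2^{2k\cdot2^{M_t}}$ for $t=T,\dots,1$. Let $W=2^{(2k)^{T+2}}$, which bounds the number of radius-$(T+1)$ views. Take $I$ from Lemma~\ref{lem:id} with $M=M_0^W$ and $g=2T+6$. We have $\log^* M_{t-1}\le\log^* M_t+3$, and hence
\[
\log^*\bigl((2|I|)^N\bigr)=O(T+\log^*(2kq)).
\]
For large enough $C$ we therefore have $n>(2|I|)^N$. We use the nodes of $I$ as identifiers from $\{1,\dots,n\}$.

An \emph{assignment} maps a PO tree to $I$ so that every arc goes to an arc of the same color. By (ii), every assignment on a subtree extends to the whole tree. Extensions into different branches can be combined freely. Paths map to non-backtracking walks, so by (i) the identifiers in any ball of radius $T+3$ are distinct.

Attach an independent random string to each identifier, and let a node use the string of its identifier. There are at most $(2|I|)^N<n$ balls of radius $T+3$ with assignments. By Observation~\ref{obs:embed} and a union bound, we can fix the strings so that $\A$ is correct around every node under every assignment.

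\paragraph{Eliminating rounds.}
Let $B_t(v)$ be the ball of radius $t$ around $v$. For $t=T,\dots,0$ we define a \emph{label} $L_t(v)$ with at most $M_t$ possible values. It is determined by the radius-$(T+1)$ view of $v$ and the identifiers in $B_t(v)$.

The label $L_T(v)$ lists, for each direction present at $v$, the value announced by $v$, rounded down to a multiple of $1/q$.

To define $L_{t-1}(v)$, fix the identifiers in $B_{t-1}(v)$. Consider a direction $\theta$ at $v$ and an extension $\xi$ of the assignment to the nodes at distance $t$ in direction $\theta$. Let $S_\theta(\xi)$ be the set of values that $L_t(v)$ takes over all extensions in the other directions. The label $L_{t-1}(v)$ lists, for each direction $\theta$ present at $v$, the family of all sets $S_\theta(\xi)$.

Call a pair of labels \emph{$(t,a)$-compatible} if it equals $(L_t(u),L_t(v))$ for some arc $u\to v$ of color $a$, in some PO tree with some assignment. We need two facts.
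\begin{enumerate}[label={\bfseries F\arabic*}]
\item If we choose one set from each family of a label $L_{t-1}(v)$, the chosen sets have a common element. Indeed, we can combine the corresponding extensions $\xi$. Every element of these sets has the same directions as $L_{t-1}(v)$.
\item If $(\alpha,\beta)$ is $(t-1,a)$-compatible, there are a set $S$ in the $(a,\text{out})$-family of $\alpha$ and a set $S'$ in the $(a,\text{in})$-family of $\beta$ such that all pairs in $S\times S'$ are $(t,a)$-compatible. Indeed, take a witnessing arc $u\to v$, and let $S$ and $S'$ be given by the identifiers in $B_{t-1}(u)\cup B_{t-1}(v)$. The elements of $S$ arise from extensions on the side of $u$, and those of $S'$ from extensions on the side of $v$. These can be combined.
\end{enumerate}

\paragraph{Going back without identifiers.}
Each identifier determines a function from radius-$(T+1)$ views to labels $L_0$. There are at most $M$ such functions. By (iii), one of them is shared by a set of identifiers that spans arcs of all colors. In a PO tree without identifiers, let every node apply this function to its view. Then every arc of color $a$ has $(0,a)$-compatible labels.

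Now repeat the following for $t=1,\dots,T$. Each arc chooses the first pair $(S,S')$ that satisfies \textbf{F2}, in a fixed order. Each node takes as its new label the first common element of the sets chosen for it, which exists by \textbf{F1}. Afterwards every arc of color $a$ has $(t,a)$-compatible labels.

Each repetition increases the radius by one, so the final labels depend only on views of radius $2T+1$. On every arc they are the rounded outputs of two adjacent nodes in a locally correct run of $\A$. So both ends agree on the value of the arc, both have load at most $1$, and one has load at least $1-2k/q$. If $\A$ outputs only multiples of $1/q$, rounding changes nothing and that endpoint is saturated. \qed

\section{Upper bound results}

For current edge values $x$, we call $s(v)=1-x[v]$ the \emph{slack} of $v$.

\subsection{Proof of Theorem~\ref{thm:linear}}

Let $d=\lfloor\Delta/2\rfloor$. The second phase of the algorithm is the following known procedure \cite{PR,AS}.

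\begin{lemma}\label{lem:finish}
Suppose we are given a $1/q$-integral fractional matching and node colors from $\{1,\dots,\chi\}$. In $O(\Delta+\log^*\chi)$ PN rounds we can increase the values so that the result is a $1/q$-integral fractional matching in which every edge with differently colored endpoints has a saturated endpoint.
\end{lemma}

\begin{proof}
Direct each such edge towards its larger color. The edges that leave their tail through port $i$ form a rooted forest $F_i$. We $3$-color all forests in parallel in $O(\log^*\chi)$ rounds \cite{CV,GPS}. The edges of $F_i$ whose tails have a given one of the three colors form node-disjoint stars. We handle these $3\Delta$ star families one after another, in two rounds each. The center of a star learns the slacks of its leaves and goes through its edges in order. It increases each edge by the smaller of the two current slacks.
\end{proof}

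\paragraph{Properties.}
Initially $x=0$ and all edges are \emph{active}. Every node keeps a \emph{history}, initially empty. The first phase has iterations $k=\Delta,\Delta-1,\dots,1$. Before iteration $k$, and at the end for $k=0$, we have:
\begin{enumerate}[label={\bfseries Q\arabic*},noitemsep]
\item $x$ is a fractional matching whose values are multiples of $2^{\lfloor k/2\rfloor-d}$.
\item Every node has at most $k$ active edges.
\item Every inactive edge has a saturated endpoint or endpoints with different histories.
\end{enumerate}
All three hold initially.

\paragraph{Iteration $k$.}
Let $\pi_v$ map the port of each active edge at $v$ to the port at the other end of that edge. The \emph{type} of $v$ is the pair $(s(v),\pi_v)$, where $\pi_v$ includes its domain.
\begin{description}
\item[Step 1: Compare.] Each node appends its type to its history and sends the type to its neighbors.
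\item[Step 2: Offer.] If $\pi_v$ is an involution of a set of exactly $k$ ports, then $v$ selects an orbit $O$ of minimum size, breaking ties by the smallest port. It offers $s(v)/|O|$ on each port of $O$. Other nodes offer nothing.
\item[Step 3: Increase.] Consider an active edge whose endpoints have the same type. If one endpoint makes an offer on it, through port $i\in O$, then the other makes the same offer, because $\pi_v(i)\in O$. The value of the edge is increased by this amount.
\item[Step 4: Deactivate.] An edge becomes inactive if its endpoints had different types or if one of them is now saturated.
\end{description}

No node offers more than its slack. If $k$ is odd, an involution of $k$ ports has a fixed point, so $|O|=1$, and $\lfloor(k-1)/2\rfloor=\lfloor k/2\rfloor$. If $k$ is even, then $|O|\le2$ and $\lfloor(k-1)/2\rfloor=\lfloor k/2\rfloor-1$. In both cases \textbf{Q1} is maintained. Step 4 maintains \textbf{Q3}.

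For \textbf{Q2}, let $v$ have exactly $k$ active edges. If one of them leads to a node of another type, it becomes inactive. Suppose instead that all of them lead to nodes of the same type as $v$. If an active port $i$ of $v$ leads to port $j$ of $u$, then $\pi_v(j)=\pi_u(j)=i$. So $\pi_v$ is an involution, and $v$ makes offers. All of them take effect, $v$ becomes saturated, and it loses all its active edges.

\paragraph{Conclusion.}
Each iteration takes $O(1)$ rounds. At the end no edge is active, and $x$ is $1/2^d$-integral. There are at most $\chi=\bigl((2^d+1)(\Delta+1)^\Delta\bigr)^\Delta$ histories, so $\log^*\chi=O(\Delta)$. We apply Lemma~\ref{lem:finish} with the histories as colors. By \textbf{Q3} the result is maximal. \qed

\subsection{Proof of Theorem~\ref{thm:log}}

We start with a simplified form of the bidding algorithm of Ben-Basat et al.\ \cite{BEKS}. What matters for us is that it gives every edge a large value.

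\begin{lemma}\label{lem:almost}
Let $\Delta\ge2$ and $0<\eps<1$. In $O(\log(\Delta/\eps))$ rounds we can find a fractional matching in which every edge has value at least $1/(2\Delta)$ and an endpoint of slack at most $\eps$.
\end{lemma}

\begin{proof}
Start with $x=0$ and a \emph{bid} $p(e)=1/\Delta$ on each edge. In each iteration, call $v$ \emph{tight} if $p[v]\ge s(v)/4$. Every edge adds $p(e)/2$ to its value. Its bid is then halved if one of its endpoints was tight, and doubled otherwise.

We maintain $p[v]\le s(v)$. Indeed, the new slack is at least half the old slack. The new sum of bids is at most half the old slack, whether or not $v$ was tight. Thus $x$ remains a fractional matching. The first iteration gives every edge the value $1/(2\Delta)$.

Bids never exceed $1$. So in $K$ iterations the bid of an edge is halved at least $(K-\log_2\Delta)/2$ times, and one of its endpoints is tight at least $(K-\log_2\Delta)/4$ times. Each time, the slack of that endpoint shrinks to at most $7/8$ of its previous value. Hence $K=O(\log(\Delta/\eps))$ suffices.
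\end{proof}

The next lemma moves a quantity from all nodes to an independent set, increasing its maximum by only a constant factor per step.

\begin{lemma}\label{lem:gather}
Let $J$ be a graph of maximum degree at most $D$ with a proper $\chi$-coloring, and let $L=2\lceil26\ln(7D\chi)\rceil$. In $O(L)$ rounds we can find sets
\[
V(J)=A_0\supseteq A_1\supseteq\dots\supseteq A_L
\]
with $A_L$ independent, together with the following weights. For each $t$, every $u\in A_{t-1}\setminus A_t$ has weights $w(u,v)\ge0$ on its neighbors $v\in A_t$ that sum to $1$, and
\[
\sum_{u\in A_{t-1}\setminus A_t}w(u,v)\le7\qquad\text{for every }v\in A_t.
\]
\end{lemma}

\begin{proof}
Let $\ell=L/2$. Encode the colors by binary words of length $\ell$, any two of which differ in at least $\ell/4$ positions. The words can be chosen greedily: by Hoeffding's inequality, each word rules out at most a fraction $e^{-\ell/8}<1/\chi$ of all words.

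Initially all nodes are \emph{alive} and every edge has bid $p(e)=1/D$. An edge is alive if both its endpoints are. We maintain that the bids of the alive edges at each node sum to at most $7$. In iteration $j=1,\dots,\ell$, call an alive edge \emph{crossing} if the words of its endpoints differ in position $j$, and do the following.
\begin{enumerate}
\item Each alive node with bit $0$ in position $j$ \emph{retires} if the bids of its crossing edges sum to at least $1$. Its weights are these bids divided by their sum.
\item The nodes with bit $1$ do the same, counting only the crossing edges that are still alive.
\item The bids of the remaining crossing edges are doubled. Then all bids are multiplied by $7/8$.
\end{enumerate}
Let $A_{2j-1}$ and $A_{2j}$ be the sets of alive nodes after steps 1 and 2. A retiring node puts weight only on alive nodes with the opposite bit, and these do not retire in the same step. Since $w(u,v)\le p(\{u,v\})$, each node receives weight at most $7$ in one step.

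After step 2, the crossing bids at each alive node sum to less than $1$. So after step 3, its alive bids sum to at most $(7+1)\cdot7/8=7$, as claimed.

An edge that is alive at the end was doubled at least $\ell/4$ times. Its bid would be at least
\[
\bigl(2^{1/4}\cdot\tfrac78\bigr)^{\ell}/D>1.04^{\ell}/D>7,
\]
because $1.04^{26}>e$. This is impossible, so $A_L$ is independent.
\end{proof}

\paragraph{Parameters.}
Let $D=\Delta^3$. Linial's algorithm \cite{Linial} colors any graph of maximum degree $D$ with $\chi=O(D^2)$ colors in $O(\log^* n)$ rounds. For these $D$ and $\chi$, the number $L$ in Lemma~\ref{lem:gather} is $O(\log\Delta)$. Put
\[
\mu=\frac{1}{8\Delta^3\,9^L},
\]
and choose the constant $c$ so that $\Delta^c\ge\Delta^3/\mu$ for all $\Delta\ge2$. Then $1/q\le\mu/\Delta^3$.

\paragraph{The algorithm.}
In Steps 3 and 4, slacks may be temporarily negative.
\begin{description}
\item[Step 1: Almost saturate.] Apply Lemma~\ref{lem:almost} with $\eps=\mu/(2\Delta)$, and round all values down to multiples of $1/q$. Every edge now has value at least $3/(8\Delta)$. It also has an endpoint of slack at most $\mu/(2\Delta)+\Delta/q\le\mu/\Delta$.

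\item[Step 2: Remove large slacks.] Let $U$ be the set of nodes of slack more than $\mu$. Each neighbor of $U$ has slack at most $\mu/\Delta$, so it lies outside $U$. It saturates itself by increasing one edge to $U$. A node of $U$ gains load at most $\mu$, so $x$ remains a fractional matching.

Delete $U$ and its neighbors, then delete isolated nodes, and call the remaining induced subgraph $G'$. Every edge outside $G'$ has a saturated endpoint outside $G'$. Every node of $G'$ has slack at most $\mu$. From now on we change only edges of $G'$.

\item[Step 3: Gather the slack.] Let $J$ join two nodes of $G'$ if their distance in $G'$ is at most $3$. Its maximum degree is at most $D$. Color $J$ and apply Lemma~\ref{lem:gather}.

To \emph{send} an amount $a$ from $u$ to a $J$-neighbor $v$, take a shortest path from $u$ to $v$ in $G'$ and add $a,-a,a$ to its successive edges, as far as it goes. This decreases $s(u)$ by $a$, changes $s(v)$ by $\pm a$, and changes no other slack.

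For $t=1,\dots,L$, every $u\in A_{t-1}\setminus A_t$ splits $s(u)$ into parts $a(u,v)$, one for each $J$-neighbor $v\in A_t$, and sends them. The parts are multiples of $1/q$, none has sign opposite to $s(u)$, and
\[
|a(u,v)|\le w(u,v)\,|s(u)|+1/q.
\]
Such parts exist: round each $w(u,v)s(u)$ up or down so that the sum is preserved.

\item[Step 4: Fix the signs.] Each $r\in A_L$ with $s(r)<0$ picks a neighbor $r'$ in $G'$ and decreases the value of $\{r,r'\}$ by $|s(r)|$.
\end{description}

\paragraph{Correctness.}
We claim that after iteration $t$ of Step 3, the nodes of $G'$ outside $A_t$ have slack $0$, and the nodes of $A_t$ have $|s(v)|\le9^t\mu$. This holds for $t=0$. In iteration $t$, each sender sends all its slack and receives nothing. Each $v\in A_t$ ends with
\[
|s(v)|\le(1+7)\,9^{t-1}\mu+D/q\le9^t\mu,
\]
which proves the claim.

Next we check that the values stay nonnegative. At most $2\Delta^2$ nodes can start a path of length at most $3$ through a given edge. In iteration $t$, each of them sends parts of total absolute value at most $9^{t-1}\mu$. So Steps 3 and 4 change the value of the edge by at most
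\[
2\Delta^2\sum_{t=1}^{L}9^{t-1}\mu+9^L\mu\le\frac{1}{32\Delta}+\frac{1}{8\Delta^3}\le\frac{1}{16\Delta}.
\]
All values therefore remain positive, and they remain multiples of $1/q$.

The nodes of $A_L$ are at pairwise distance at least $4$ in $G'$. So in Step 4 the nodes $r'$ are distinct and lie outside $A_L$, and each goes from slack $0$ to a positive slack while $r$ becomes saturated. Now all slacks are nonnegative. Each $r\in A_L$ accounts for at most one unsaturated node, namely $r$ or $r'$, and $G'$ has no other unsaturated nodes. Any two of these nodes are at distance at least $2$. Thus $x$ is a maximal fractional matching.

\paragraph{Running time.}
Step 1 takes $O(\log(\Delta/\mu))=O(\log\Delta)$ rounds. One round in $J$ costs three rounds in $G$, so Step 3 takes $O(L+\log^* n)$ rounds. Steps 2 and 4 take $O(1)$ rounds. \qed

\section{Conclusions}

For $\Delta\le2^{\sqrt{\log n}}$, there are two optimal ways to find a maximal fractional matching. One takes $\Theta(\Delta)$ rounds, needs no identifiers, and uses the smallest denominators possible in that setting. The other takes $\Theta(\log\Delta+\log^* n)$ rounds and uses polynomial denominators.

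Two ranges remain open. For larger $\Delta$, our bounds leave a gap between $\Omega(\sqrt{\log n})$ and $O(\log\Delta)$. For $q<\Delta^c$ we do not know the complexity of $1/q$-integral solutions in general, and our constant $c$ is large. In particular, can $O(\log\Delta+\log^* n)$ rounds be achieved with $q=O(\Delta)$?

\end{document}
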